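# Periodic orbits determine a generic polygonal billiard table

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bobok and Troubetzkoy proved that a rational polygon is determined by the homotopy classes of its periodic billiard trajectories. For every $k\ge3$ we prove the same for a dense $G_\delta$ set of $k$-gons. In both the rational and the generic case, we show that an inclusion between the sets of homotopy classes suffices. The main step is a closing lemma, which shows that stable periodic trajectories are dense in the phase space of a generic polygon.

## 1. Introduction

Let $\mathcal P_k\subset\mathbb C^{k-2}$ be the open set of simple $k$-gons with no angle equal to $\pi$, with vertices labelled counterclockwise and the first two placed at $0$ and $1$. Let $S_P$ be the double of $P$ with its vertices removed. Let $D(P)$ be the set of free homotopy classes of closed geodesics of $S_P$. Such a class records the cyclic sequence of sides hit by a periodic billiard trajectory [BT, §2].

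Call two polygons *equivalent* if they are similar, or if they are affinely equivalent and all their angles are multiples of $\pi/2$. A *word* of $P$ is a finite block of the sequence of sides hit by a bi-infinite trajectory. A periodic trajectory is *stable* if it persists in all nearby polygons.

### Previous results

* Bobok and Troubetzkoy [BT] proved that if $P$ is rational and $D(P)=D(Q)$, then $P$ and $Q$ are equivalent.
* Duchin, Erlandsson, Leininger and Sadanand [DELS] treated arbitrary polygons, but with different data. They require equality of the sets of codes of all bi-infinite trajectories, or of all generalized diagonals.
* Periodic trajectories are dense in the phase space of rational polygons [BGKT] and of right triangles [T]. For general polygons, a recent preprint of Forni [Fo2] gives the existence of one periodic trajectory. We do not use that result.

To my knowledge, neither density of periodic trajectories nor rigidity from periodic data was known for generic polygons, even for triangles.

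### New results

**Theorem A.** *For every $k\ge3$ there is a dense $G_\delta$ set $\mathcal R_k\subset\mathcal P_k$ such that each $P\in\mathcal R_k$ has a sequence $(\gamma_n)$ of stable periodic trajectories with the following properties.*

1. *Every nonempty open subset of the phase space meets all but finitely many $\gamma_n$.*
2. *Every $Q\in\mathcal P_k$ with $[\gamma_n]\in D(Q)$ for infinitely many $n$ is similar to $P$.*

**Theorem B.** *Let $P,Q\in\mathcal P_k$ be arbitrary. If every word of $P$ is a word of $Q$, then $P$ and $Q$ are equivalent.*

**Corollary C.** *Let $P$ be rational, a right triangle, or a member of $\mathcal R_k$. Then every $Q$ with $D(P)\subset D(Q)$ is equivalent to $P$.*

Corollary C contains the rigidity theorem of [BT]. Theorem B is a one-sided strengthening of the theorem of [DELS], and its proof uses their result. Genericity is in the sense of Baire: I do not prove that $\mathcal R_k$ has full measure, or that every polygon is rigid.

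To prove the closing lemma we perturb a rational polygon whose unfolding has a large $GL_2^+(\mathbb R)$-orbit closure (§3). After renormalization by the Teichmüller flow, the perturbation becomes a linear object, which we call a bending (§4). On almost every surface, every bending with nontrivial rotational part creates a null-homologous closed geodesic (§5). In §6 we transfer this geodesic back to a polygon.

## 2. Conventions and quoted results

For a half-translation surface $X$, let $X^\circ$ be the complement of the singularities and $\hat X$ the orientation double cover. Let $\tilde X$ be the metric completion of the universal cover of $X^\circ$; the added points are its *vertices*. Triangulations are by saddle connections, and cylinders are maximal. Put $g_t(x,y)=(e^{-t}x,e^ty)$.

Call a stratum $\mathcal Q=\mathcal Q(d_1,\dots,d_{2p})$ of quadratic differentials *admissible* if $p$ is even, all $d_i\equiv1\pmod 4$, all $d_i\ge5$, and some order occurs exactly once. The genus is then at least $6$ and there is no hyperelliptic component, so $\mathcal Q$ is connected [L]. Let $\mu$ be the Masur–Veech probability measure on the unit-area locus $\mathcal Q_1$. It is ergodic for $g_t$. Bundles over $\mathcal Q$ are understood in the orbifold sense.

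We use the following results. Those about abelian differentials apply to $\mathcal Q$ through the proper finite-to-one map $X\mapsto\hat X$.

**(F1)** On a connected translation surface with finitely many marked points, almost every direction has no saddle connection and is minimal and uniquely ergodic [KMS].

**(F2)** A closed $GL_2^+(\mathbb R)$-invariant subset of a stratum is a finite union of affine invariant submanifolds. In particular, it is locally a finite union of complex subspaces in period coordinates [EMM]. For every unit-area $M$ and almost every $\theta$, the forward $g_t$-orbit of $e^{i\theta}M$ equidistributes for the affine measure on the orbit closure [CE].

**(F3)** Let $V\subset H^1(M;\mathbb C)$ be the image of the tangent space to the orbit closure of $(M,\omega)$. It is defined over a real number field [W]. Its distinct Galois conjugates form mutually orthogonal flat subbundles compatible with the Hodge decomposition [W, Fi]. Hence, by the Ahlfors–Rauch formula, $\int_M\eta\,\eta'\,\bar\omega/\omega=0$ for holomorphic forms $\eta,\eta'$ in distinct conjugates; see [MW].

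**(F4)** The number of cylinders of circumference at most a given constant is $\mu$-integrable [EMa].

**(F5)** For every ergodic $g_t$-invariant probability measure on a stratum of abelian differentials, the second Kontsevich–Zorich exponent satisfies $\lambda_2<\lambda_1=1$ [Fo1].

**(F6)** If two distinct billiard trajectories have the same forward code, then they are periodic [GKT].

**(F7)** Two polygons with the same codes of generalized diagonals are equivalent [DELS, Corollary 1].

## 3. Rational polygons with large orbit closure

Suppose $P$ has angles $\pi m_i/N$, where $N\ge8$ is a power of $2$ and $m_1$ is odd. Its unfolding $(M,\omega)$ is a cyclic cover of the double of $P$. The deck group has a generator $\rho$ with $\rho^*\omega=\zeta\omega$, where $\zeta=e^{2\pi i/N}$. Let $Y_P=M/\rho^{N/2}$, scaled to have unit area.

**Proposition 3.1.** *Let $\mathcal U\subset\mathcal P_k$ be nonempty and open. For all large $N=2^m$, the set $\mathcal U$ contains such a polygon $P$ for which $Y_P$ lies in an admissible stratum and the forward $g_t$-orbit of $e^{i\theta}Y_P$ equidistributes for $\mu$, for almost every $\theta$.*

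The proof follows the method of Mirzakhani and Wright [MW].

*Proof.* **Angles.** Write the angles as $\pi x_i$. Start with a polygon in $\mathcal U$ for which $1,x_1,\dots,x_{k-1}$ are rationally independent. By Kronecker's theorem there are integers $u\equiv2\pmod4$ and $n_i$ such that $\epsilon_i=ux_i-n_i$ satisfies
$$|\epsilon_i|<\min(x_i,1/k)\qquad(1\le i\le k).$$
Since $\sum\epsilon_i$ is an integer, it is $0$. Shrink $\mathcal U$ so that these inequalities hold throughout it, and so that $x_1\notin\{x_i,x_i/2\}$ for $i>1$.

Choose $j\in\{0,1,2,3\}$ with $4\mid k+j$; then $k-j\ge2$. For large $N$, the set $\mathcal U$ contains polygons with $x_i=m_i/N$, where
$$m_i\equiv3\pmod4\quad(i\le k-j),\qquad m_i\equiv6\pmod8\quad(i>k-j).$$
Indeed, the congruence for $m_1$ follows from the others and from $\sum m_i=(k-2)N$.

A vertex of the first kind gives one zero of $Y_P$, of order $m_i-2$. A vertex of the second kind gives two zeros of order $m_i/2-2$. So $Y_P$ lies in an admissible stratum $\mathcal Q$, and $M=\hat Y_P$.

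Let $E_a\subset H^1(M;\mathbb C)$ be the $\zeta^a$-eigenspace of $\rho^*$. All zeros have odd order, so the tangent space to $\mathcal Q$ is $\bigoplus_{a\text{ odd}}E_a$.

**Side lengths.** Let $\theta_i$ be the directions of the sides. A class in $E_1$ is determined by its periods $\ell_ie^{i\theta_i}$ on the sides of one copy of $P$. The complex numbers $\ell_i$ are subject only to $\sum\ell_ie^{\pm i\theta_i}=0$. Thus $E_1$ is the complexification of the space of side lengths.

We may therefore choose $P\in\mathcal U$ so that $[\omega]$ lies in no proper subspace of $E_1$ defined over $\overline{\mathbb Q}$. The space $V$ of (F3) then contains $E_1$.

**Galois conjugates.** By the Schwarz–Christoffel formula, $\omega=c\prod(z-z_i)^{x_i-1}dz$. The function
$$\varphi=\prod(z-z_i)^{\epsilon_i}=\Big(\frac{\omega}{c\,dz}\Big)^{u}\prod(z-z_i)^{u-n_i}$$
is meromorphic on $M$. Since $x_i\pm\epsilon_i>0$ and $\sum\epsilon_i=0$, the forms $\eta_\pm=\varphi^{\pm1}\omega\in E_{1\pm u}$ are holomorphic. Moreover,
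$$\int\eta_+\eta_-\,\bar\omega/\omega=\int\omega\bar\omega\ne0.$$

Take automorphisms $\sigma_\pm$ of $\mathbb C$ with $\sigma_\pm\zeta=\zeta^{1\pm u}$. Then $\eta_\pm\in\sigma_\pm V$, so $\sigma_+V=\sigma_-V$ by (F3). Hence $V$ is preserved by $\sigma_-^{-1}\sigma_+$, as well as by complex conjugation.

These two automorphisms induce the elements $(1+u)/(1-u)\equiv5\pmod 8$ and $-1$ of $(\mathbb Z/N)^\times$, which generate that group. So $V$ contains $E_a$ for every odd $a$, and the orbit closure of $M$ is the image of $\mathcal Q$.

By (F2), for almost every $\theta$, any limit of the orbit measures of $e^{i\theta}Y_P$ has the same image as $\mu$ under $X\mapsto\hat X$. It is therefore an absolutely continuous invariant probability measure, so it equals $\mu$. ∎

## 4. Bendings

Fix an admissible stratum $\mathcal Q$ and $X\in\mathcal Q$. The developing map $(x,y):\tilde X\to\mathbb R^2$ satisfies $(x,y)\circ\gamma=\chi(\gamma)(x,y)+\text{const}$ for $\gamma\in\pi_1(X^\circ)$, where $\chi(\gamma)=\pm1$.

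A *bending* of $X$ is a real function $G$ on the vertices of $\tilde X$ such that
$$\chi(\gamma)\,G\circ\gamma-G=b(\gamma)\,x+c(\gamma)\qquad(\gamma\in\pi_1(X^\circ))\tag{1}$$
for some constants $b(\gamma),c(\gamma)$. Then $b$ is a homomorphism, so $b\in H^1(X^\circ;\mathbb R)$. If we change the sign of the developing map, we also change the sign of $G$. Let $\mathcal V(X)$ be the space of bendings modulo the functions $\alpha+\beta x$.

The constants $b,c$ can be prescribed arbitrarily on free generators of $\pi_1(X^\circ)$. They determine $G$, because each vertex is fixed by an element with $\chi=-1$. So $\mathcal V$ is a finite-dimensional vector bundle over $\mathcal Q$. Its topology is that of convergence at each vertex, modulo functions $\alpha+\beta x$.

A lower triangular matrix $h\in GL_2^+(\mathbb R)$ only rescales $x$. Thus the same function $G$ is a bending of $hX$. In particular, $g_t$ acts on $\mathcal V$, and it multiplies $b$ by $e^t$.

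Given a triangulation, extend $G$ affinely over the triangles and write
$$dG=\Phi\,dx+\Psi\,dy.$$
By (1), we have $\Phi\circ\gamma=\Phi+b(\gamma)$ and $\Psi\circ\gamma=\Psi$.

If $D_\epsilon=(x,y+\epsilon G)$ preserves orientation on every triangle, it is the developing map of an affine structure on $X^\circ$. The linear holonomy of this structure is abelian, since $\gamma$ has linear part $\chi(\gamma)\left(\begin{smallmatrix}1&0\\ \epsilon b(\gamma)&1\end{smallmatrix}\right)$.

**Definition.** The pair $(X,G)$ is *good* if, for some triangulation and some such $\epsilon\in\mathbb R$, this affine structure has a nonvertical closed straight curve that is null-homologous in $X^\circ$.

Goodness depends only on the class of $G$ in the projective bundle $\mathbb P\mathcal V$, and it is invariant under lower triangular matrices. The next lemma is the usual stability criterion for periodic trajectories; compare [GSV, H].

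**Lemma 4.1.** *Fix a triangulated punctured surface. Let $D_n,D$ be developing maps of affine structures with abelian linear holonomy, affine and orientation preserving on each triangle. Suppose $D_n\to D$ at every vertex. If $D$ has a null-homologous closed straight curve, then for large $n$ so does $D_n$, crossing the same edges, and the developed lines converge.*

*Proof.* In all these structures the holonomy of the curve is a translation. A line parallel to this translation gives the required closed curve exactly when it strictly separates the left endpoints of the crossed edges from their right endpoints. Modulo the translation, these are finitely many strict inequalities. ∎

Consequently, goodness is an open condition in $\mathbb P\mathcal V$, and null-homologous closed geodesics of $S_P$ are stable.

Let $W$ be either $X$ or the complement of a cylinder. Fix a direction, parallel to the cylinder in the second case. Call $W$ *driftless* in this direction if all its saddle connections in this direction lie in $\partial W$, and the flow on its orientation double cover is minimal and uniquely ergodic.

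**Lemma 4.2.** *Let $W$ be driftless. Let $\Phi$ be constant on each triangle of a lifted triangulation of $X$, with $\Phi\circ\gamma-\Phi$ constant for each $\gamma$. Let $\sigma_n\subset W$ be segments of length at most $\ell_n\to\infty$, whose directions tend to the driftless direction. Then the oscillation of $\Phi$ on a lift of $\sigma_n$ is $o(\ell_n)$.*

*Proof.* Along a leaf, the change of $\Phi$ is a Birkhoff sum of its jumps across edges. This is a sum of a step function over a minimal, uniquely ergodic interval exchange. Its mean is zero, because the deck involution of the double cover reverses every crossing. Hence $\Phi$ changes by $o(R)$ on regular leaf segments of length at most $R$, uniformly.

Fix $R$. A limit of subsegments of the $\sigma_n$ of length at most $R$ is a concatenation of leaf segments. The number of singularities on it is bounded independently of $R$. Indeed, it can follow only boundary saddle connections, and it cannot follow one twice, since $W$ contains no cylinder in this direction.

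Passing a singularity changes $\Phi$ by $O(1)$. So for large $n$, the change of $\Phi$ on each such subsegment is $o(R)+O(1)$. Sum over the subsegments, divide by $\ell_n$, and let $n\to\infty$ and then $R\to\infty$. ∎

## 5. Bendings with $b\neq0$ are almost always good

**Proposition 5.1.** *For $\mu$-almost every $X$, every bending of $X$ with $b\ne0$ is good.*

### 5.1 Twisting along a cylinder

A vertical cylinder $C$ on $Z\in\mathcal Q$ defines a bending $G_C$, up to sign, as follows. Orient the core of $C$, and use charts on $C$ in which it points upward. On $\tilde Z$, solve
$$dF=1_C\,dx,\qquad dG_C=F\,dx.$$
Both forms are closed, and $G_C$ depends continuously on $(Z,C)$.

Let $v_s(x,y)=(x,y+sx)$. Call $(Z,C)$ *typical* if $Z\setminus C$ is driftless in the vertical direction and $v_{s_n}(Z,C)\to(Z,C)$ for some $s_n\to\infty$.

**Lemma 5.2.** *Suppose $(Z,C)$ is typical and $(Z,G_C)$ is good. Let $X\in GL_2^+(\mathbb R)Z$ be a surface on which $C$ is not vertical. Then every bending $G$ of $X$ with $b(C)\neq0$ is good.*

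*Proof.* Write $(\xi,\eta)$ for the coordinates of $Z$. After applying a lower triangular matrix, $X$ has coordinates $(x,y)=(\kappa\xi+\eta,-\xi)$ for some $\kappa$. Put $\epsilon_n=1/(\kappa-s_n)$, and let $Z_n$ be the surface with coordinates
$$x_n=\epsilon_nx,\qquad y_n=\eta+s_n\xi.$$
It is a lower triangular image of $X$. Since $x_n=\xi+\epsilon_ny_n$, we have $(Z_n,C)\to(Z,C)$.

Let $a=b(C)/\ell$, where $\ell$ is the circumference of $C$ on $Z$. We claim that
$$(Z_n,\epsilon_n^2G)\to(Z,aG_C)\quad\text{in }\mathcal V.$$
The lemma then follows from openness and invariance of goodness.

Define $\Phi,\Psi$ using a fixed triangulation of $X$. Then
$$\epsilon_n^2\,dG=\epsilon_n\Phi\,dx_n-\epsilon_n^2\Psi\,d\xi,\tag{2}$$
and $\Psi$ is bounded. Fix also a triangulation of $Z$. Each edge $\sigma$ has a counterpart $\sigma_n$ on $Z_n$. In the coordinates $(\xi,\eta)$, the segment $\sigma_n$ has bounded $\xi$-extent and length $O(s_n)$. In particular, it meets $C$ in a bounded number of segments.

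Suppose $\sigma$ is not vertical. Then the direction of $\sigma_n$ in the coordinates $(\xi,\eta)$ tends to the vertical. On its parts outside $C$, Lemma 4.2 gives $\epsilon_n\Delta\Phi=o(1)$. On a lift of $C$ the function $\Phi-a\eta$ is periodic, so on the parts inside $C$ we get $\epsilon_n\Delta\Phi=a\,\Delta x_n+o(1)$.

Thus the increments of $\epsilon_n\Phi$ along $\sigma_n$ converge uniformly to those of $aF$ along $\sigma$. The same holds if $\sigma$ is vertical, since then $\sigma_n$ has length $o(s_n)$ and $F$ is constant on $\sigma$. Turning through a corner of a triangle changes $\epsilon_n\Phi$ by $O(\epsilon_n)$.

Normalize $G,\Phi,G_C,F$ to vanish at the start of a base edge. Each vertex is reached from there by a fixed finite sequence of edges and corners. Integrating (2) along this sequence proves the claim. ∎

### 5.2 A model surface

Put $L=2p+1$ and take the annulus $(\mathbb R/2L\mathbb Z)\times[0,1]$. Over $[0,L]$, label its boundary from left to right as follows:
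$$\begin{array}{ll}
\text{top:}& h_0'\;h_1\;h_2'\;h_3\cdots h_{p-2}'\;h_{p-1}\;f'\;e\;s_0,\\[2pt]
\text{bottom:}& h_0\;s_1\,h_1\;s_2\,h_2\cdots s_{p-1}\,h_{p-1}\;e\;f.
\end{array}$$
For $p=2$ the top word is $h_0'h_1f'es_0$. Over $[L,2L]$ use the same words, exchanging each of $h_i,e,f$ with its primed version and keeping the $s_i$.

The letter $s_0$ has length $p-1$, and every other letter has length $1$. Glue the two copies of each $s_i$ by a half-turn. Glue all other pairs, the *translation letters*, by translations.

Each corner between adjacent letters has angle $\pi$. Following the gluings, we find these singularities:

* For $1\le i<p$, the three corners $h_{i-1}|s_i$, $s_i|h_i'$, $h_{i-1}|h_i'$ form a simple zero.
* The seven corners $f|h_0'$, $s_0|h_0'$, $e|s_0$, $e|f$, $h_{p-1}'|f$, $h_{p-1}'|e'$, $f|e'$ form a zero of order $5$.

Exchanging primes gives all the remaining singularities. So there are $2p$ zeros. They are the left endpoints of $h_i,h_i'$ for $1\le i<p$, and of $e,e'$.

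Subdivide a translation letter $w$ into $a_1a_2w$ on the bottom and $a_2a_1w$ on the top. This adds four corners to its left endpoint and creates no new singularity. Repeating this operation, without subdividing $h_0$ or $h_0'$, gives a surface $X_*\in\mathcal Q$. The two bands over $[0,1]$ and $[L,L+1]$ form a vertical cylinder $C_*$.

**Lemma 5.3.** *The pair $(X_*,G_{C_*})$ is good.*

*Proof.* On the universal cover of the annulus, $G=G_{C_*}$ is a convex function of $x$, and $G''$ is the indicator function of $[0,1]+L\mathbb Z$. Let $x_0=3/2$, the midpoint of the first copy of $s_1$. Let $\lambda$ be the affine function that agrees with $G$ at $x_0$ and $x_0+2L$. Then $\lambda>G$ strictly between these points, and $\lambda<G$ outside them.

For small $\epsilon>0$, let $\Gamma$ be the graph
$$y=\epsilon(\lambda(x)-G(x)),\qquad x_0\le x\le x_0+2L.$$
It is straight in the coordinates $(x,y+\epsilon G)$. So is its translate $\Gamma'$ by $L$, since $G''$ has period $L$.

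The half-turn gluing of $s_1$ preserves slopes. Hence the straight continuation of $\Gamma$ is $\Gamma'$ run backward, and the continuation of that is $\Gamma$ again. Both $\Gamma$ and $\Gamma'$ are loops freely homotopic to the core of the annulus. So the closed curve $\Gamma\cdot(\Gamma')^{-1}$ is null-homologous in $X_*^\circ$.

Triangulate the annulus by segments joining bottom corners to top corners. In the new coordinates, the top corners lie above the line of $\Gamma$. The bottom corners lie below it when $x_0<x<x_0+2L$, and above it otherwise. The same holds for $\Gamma'$. So the developed line strictly separates the endpoints of every edge crossed, including $s_1$. As in Lemma 4.1, it gives a closed straight curve for the piecewise affine extension of $G$. ∎

This curve is modelled on the Fagnano orbit of a thin acute triangle.

Consider the pairs $(Z,C)$ near $(X_*,C_*)$ with $C$ vertical. Let $\mathcal N$ be the relatively open subset in which $h_0'$ overhangs $h_0$ on both sides. Then $C$ passes through all of $h_0$, and $h_0'$ has a left piece $l$ and a right piece $r$ outside $C$. The set $\mathcal N$ accumulates at $(X_*,C_*)$. By Lemma 5.3, we may take it so small that $(Z,G_C)$ is good for all its members.

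**Lemma 5.4.** *Almost every $(Z,C)\in\mathcal N$ is typical.*

*Proof.* **Recurrence.** Lift $\mu$ to the space of all pairs consisting of a unit-area surface and a cylinder on it. Shearing the whole surface parallel to the cylinder preserves this measure. Indeed, it fixes the holonomy of the cylinder and acts with determinant one on the other period coordinates. The invariant sets on which the circumference is bounded have finite measure by (F4). So almost every pair is recurrent. Recurrence is $GL_2^+(\mathbb R)$-invariant, so it holds almost everywhere on $\mathcal N$.

**Driftlessness.** The complement $Z\setminus C$ consists of two regions with vertical sides. Omitting the subdivisions, their top and bottom words are
$$\begin{pmatrix}r\;h_1h_2'\cdots h_{p-1}\,f'e\,s_0\\ s_1h_1\cdots s_{p-1}h_{p-1}\,e\,f\;l\end{pmatrix},\qquad
\begin{pmatrix}h_1'h_2\cdots h_{p-1}'\,f\,e's_0\;l\\ r\;s_1h_1'\cdots s_{p-1}h_{p-1}'\,e'f'\end{pmatrix}.$$
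The vertical dynamics depends only on the vector $\mathbf x$ of widths of the letters. This vector ranges over an open subset of the space on which top and bottom widths agree in each region.

Assign new vertical components $\mathbf y$ to the letters:

* $s_0$ and $s_1$ receive $-(p+1)$;
* $l$, $r$ and the other $s_i$ receive $0$;
* every other displayed letter receives $1$, shared equally among its subdivisions.

Each of the four rows has sum zero. In each region the top broken line lies strictly above the bottom one, except at their two common endpoints. Thus $(\mathbf x,\mathbf y)$ defines two simple polygons. They glue to a closed half-translation surface with the same vertical return map to the letters as $Z\setminus C$.

The two polygons are glued along $r$ by a translation and along $s_1$ by a half-turn, so the orientation double cover is connected. Replacing $\mathbf x$ by $\mathbf x+s\mathbf y$ shears this surface. By (F1), the widths $\mathbf x+s\mathbf y$ give a driftless complement for almost every small $s$. Fubini's theorem finishes the proof. ∎

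### 5.3 Enough cylinders

The set $\mathcal C=GL_2^+(\mathbb R)\mathcal N$ is open in the space of pairs. Let $\Lambda(X)\subset H_1(X^\circ;\mathbb R)$ be the span of the cores of the cylinders $C$ with $(X,C)\in\mathcal C$.

**Lemma 5.5.** *For almost every $X$, we have $\Lambda(X)=H_1(X^\circ;\mathbb R)$.*

*Proof.* Cylinders persist under perturbation. So the set where $\dim\Lambda$ is maximal is open and invariant, and $\Lambda$ is locally constant on it. By ergodicity and (F2), its complement is locally a finite union of proper complex subspaces, which cannot disconnect a ball. Hence $\Lambda$ extends from this set to a flat subbundle over $\mathcal Q$.

Let $\Lambda_*$ be the fibre of this subbundle at $X_*$. It contains $C_*$. Fully twisting any cylinder $K$ of $X_*$ gives a loop in $\mathcal Q$ with monodromy $v\mapsto v\pm\langle v,K\rangle K$. So $K\in\Lambda_*$ whenever $K$ has nonzero algebraic intersection with an element of $\Lambda_*$. We apply this three times.

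1. The core $H$ of the annulus has $\langle H,C_*\rangle=\pm2$, so $H\in\Lambda_*$.
2. For a translation letter $w$, the segment joining the midpoints of its two copies is the core $w^*$ of a cylinder. It crosses $H$ once, so $w^*\in\Lambda_*$.
3. For $1\le i<p$, join the midpoint of the first copy of $s_i$ to the midpoint of either copy of $s_0$. This segment and its translate by $L$ form the core $K_i^\pm$ of a cylinder, where the sign records the choice of copy. They cut the annulus into two parallelograms. The bottom copies of $e,f$ lie in the same parallelogram, and their top copies lie in different ones. So $K_i^\pm$ has odd intersection with one of $e^*,f^*$, and $K_i^\pm\in\Lambda_*$.

A class in $H_1(X_*^\circ;\mathbb R)$ is determined modulo $H$ by its algebraic crossing numbers with the letters. The curve $w^*$ crosses only $w$. The curve $K_i^\pm$ crosses only $s_i$ and $s_0$, with crossing numbers $(1,\pm1)$. So these curves and $H$ span. ∎

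*Proof of Proposition 5.1.* Almost every $X$ has no vertical cylinder and satisfies Lemma 5.5. By Lemma 5.4, for almost every $X$, each $(X,C)\in\mathcal C$ is the image of a typical member of $\mathcal N$. If $b\ne0$, then $b(C)\ne0$ for one of these cylinders, and Lemma 5.2 applies. ∎

## 6. The closing lemma

**Lemma 6.1.** *Suppose the forward orbit of $Y\in\mathcal Q_1$ equidistributes for $\mu$. Let $G$ be a bending of $Y$ whose class $b$ is nonzero on the loop around some singularity. Then $g_t(Y,[G])$ accumulates, as $t\to\infty$, at a good point of $\mathbb P\mathcal V$.*

*Proof.* Let $\nu$ be a weak limit of the normalized orbit measures in $\mathbb P\mathcal V$. The fibres are compact, so $\nu$ is a probability measure projecting to $\mu$. By Proposition 5.1, it suffices to show that $\nu\{b\ne0\}>0$. Suppose instead that $\nu$ is carried by $\mathbb P\mathcal V_0$, where $\mathcal V_0=\{b=0\}$.

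Taking differences along edges identifies $\mathcal V_0(X)$ with $H^1_-(\hat X;\mathbb R)/\mathbb R[dx]$, where the minus sign denotes the anti-invariant part. The flow acts on it by the Kontsevich–Zorich cocycle. The line $\mathbb R[dx]$ carries the exponent $1$. By (F5), the exponents of $\mathcal V_0$ are therefore smaller than some $\lambda\in(0,1)$.

Choose $\eta>0$ with $\lambda+16\eta<1$. Fix a continuous norm on $\mathcal V$ and a relatively compact open set $K\ni Y$ with $\mu(K)>1-\eta$. Since $g_t$ multiplies $b$ by $e^t$, the hypothesis on $b$ gives
$$\|g_tG\|\ge c\,e^t\qquad\text{whenever }g_tY\in K.\tag{3}$$

We also have
$$\|g_t|_{\mathcal V(X)}\|\le C_Ke^{2t}\qquad\text{whenever }X,\,g_tX\in K,\ t\ge0.\tag{4}$$
To see this, triangulate $X$ and $g_tX$ with geometry bounded in terms of $K$. For a unit bending of $X$, both $\Psi$ and the jumps of $\Phi$ are bounded. The norm at $g_tX$ is controlled by the values of the bending on a bounded connected family of triangles of $g_tX$. The edges of that family cross $O(e^t)$ triangles of $X$. After normalization, $\Phi$ is $O(e^t)$ on these edges, so the bending is $O(e^{2t})$.

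Take $R\ge\log C_K$ large. By the Oseledets theorem, the open set
$$\Omega=\{(X,[G']):\ X,\,g_RX\in K,\ \ \|g_RG'\|<e^{\lambda R}\|G'\|\}$$
has $\nu(\Omega)>1-3\eta$. So for arbitrarily large $m$ there is $t_0\in[0,R)$ such that the orbit lies in $\Omega$ at no fewer than $(1-4\eta)m$ of the times $t_0+jR$, $0\le j<m$.

Each such time starts an interval of length $R$ over which the norm grows by a factor less than $e^{\lambda R}$. Let $t\ge(1-4\eta)mR$ be the end of the last of these intervals.

The remaining gaps in $[0,t]$ have total length at most $(4\eta m+1)R$, and the orbit is over $K$ at their endpoints. All gaps but the first have length at least $R$. By (4),
$$\log\|g_tG\|\le(\lambda+12\eta)mR+O_R(1).$$
For large $m$ this contradicts (3). ∎

A *box* is the product of an open disc in the plane and an open arc of directions.

**Theorem 6.2 (closing lemma).** *Let $\mathcal U\subset\mathcal P_k$ be nonempty and open. Fix finitely many boxes whose closed discs lie in the interior of every polygon in $\mathcal U$. Then some polygon in $\mathcal U$ has a null-homologous periodic trajectory that meets all these boxes.*

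*Proof.* Take $P\in\mathcal U$ from Proposition 3.1, with $2\pi/N$ smaller than the length of each arc. Rotate $Y=Y_P$ so that its forward orbit equidistributes and, using (F1), so that $Y$ is driftless in the horizontal direction. By minimality, every infinite regular horizontal ray projects to a billiard trajectory meeting all the boxes.

**The bending.** Choose a smooth family $P_\delta$ with $P_0=P$, whose angles are affine functions of $\delta$, not all constant. Triangulate these polygons by the same diagonals. Lifting through $Y^\circ\to S_P$ gives flat cone metrics $Y_\delta$ on $Y$, with a common triangulation $\tau_0$.

Choose developing maps $z_\delta$ depending smoothly on $\delta$, with $z_0=x+iy$. They satisfy
$$z_\delta\circ\gamma=\chi(\gamma)e^{i\delta b(\gamma)}z_\delta+c_\delta(\gamma),$$
where $b$ is a homomorphism that is nonzero around some singularity. Differentiating shows that $G=\operatorname{Im}\partial_\delta z_\delta|_{\delta=0}$ satisfies (1).

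By Lemma 6.1, there are $t_n\to\infty$ such that $g_{t_n}(Y,[G])$ converges to a good pair $(X,[G_*])$. Let the triangulation $\tau$ and the number $\epsilon$ witness its goodness. For large $n$, the triangulation $\tau$ corresponds to a triangulation $\tau_n$ of $Y$. Write $T=e^{t_n}$.

Fix a nonvertical base edge in $\tilde X$. Identify universal covers so that its counterpart in $\tilde Y$ starts in a fixed finite union of $\tau_0$-triangles. Translate so that $z_\delta$ vanishes at its initial vertex. Choose $\beta_n$ so that $G-\beta_nx$ vanishes at its other end too, and normalize $G_*$ in the same way.

Up to the overall sign of $z_\delta$, there are numbers $A_n$ such that at every vertex
$$x/T\to x_*,\qquad Ty\to y_*,\qquad (G-\beta_nx)/A_n\to G_*.$$
The last bending has class $Tb/A_n$ on $g_{t_n}Y$. Evaluating it around the singularities gives $T/A_n=O(1)$. Therefore
$$\delta_n:=\frac{\epsilon}{TA_n}=O(T^{-2}).$$

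**The error estimate.** Any fixed finite connected family of edges of the lift of $\tau_n$, containing the base edge, crosses $O(T)$ triangles of $\tau_0$. So the value of $z_\delta$ at one of its vertices is a sum of $O(T)$ terms
$$\pm e^{i\delta b(\gamma)}w(\delta).$$
Here $w$ belongs to a fixed finite set of smooth edge vectors, and $\gamma$ is the deck transformation locating the triangle.

The edges of $\tau_n$ that are nonvertical in $X$ have directions in $Y$ tending to the horizontal. The other edges have length $o(T)$. Hence Lemma 4.2 gives $b(\gamma)=o(T)$, uniformly over the terms of the sum.

At each vertex we therefore have $\partial_\delta z_\delta=o(T^2)$ and $\partial_\delta^2z_\delta=o(T^3)$, uniformly for small $\delta$. In particular $\beta_n=o(T)$. Taylor's formula gives, uniformly for $|\delta|\le|\delta_n|$,
$$\operatorname{Re}(e^{-i\delta\beta_n}z_\delta)=x+o(1),\qquad
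\operatorname{Im}(e^{-i\delta\beta_n}z_\delta)=y+\delta(G-\beta_nx)+o(1/T).$$
Thus at each vertex, uniformly for $s\in[0,1]$,
$$g_{t_n}\big(e^{-is\delta_n\beta_n}z_{s\delta_n}\big)\longrightarrow(x_*,\,y_*+s\epsilon G_*).\tag{5}$$

**The periodic trajectory.** The limit triangles in (5) are positively oriented for all $s\in[0,1]$, since their areas are affine in $s$. So for large $n$, the triangles of $\tau_n$ with vertices placed by $z_{s\delta_n}$ never degenerate.

The set of $s$ for which $\tau_n$ is realized as a geodesic triangulation of $Y_{s\delta_n}$ is then open and closed, and it contains $0$. So it contains $1$. By (5) and Lemma 4.1, $Y_{\delta_n}$ has a closed regular geodesic $\Gamma_n$ that is null-homologous in $Y^\circ$. Its projection is a null-homologous periodic trajectory of $P_{\delta_n}$, and $P_{\delta_n}\in\mathcal U$ for large $n$.

It remains to see that this trajectory meets the boxes. The limit line is nonvertical, and the rotation angles $\delta_n\beta_n$ and $\delta_nb(\gamma)$ above tend to zero. Hence a subsequence of tangent vectors to the $\Gamma_n$, chosen away from the singularities, converges to a horizontal vector of $Y$.

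There is no horizontal saddle connection, so at least one of the two rays through that vector is regular. A finite part of this ray meets all the boxes. So does $\Gamma_n$, suitably oriented, for large $n$ in the subsequence. ∎

## 7. Proof of Theorem B

Let $\Delta_P$ be the completed universal cover of $S_P$. It is a tree of copies of $P$ glued along sides. The link of each vertex is a line, so $\Delta_P$ is CAT(0). Identify the vertices of $\Delta_P$ and $\Delta_Q$ combinatorially.

The code of a saddle connection is determined by its two endpoints. By (F7), it suffices to prove that the same pairs of vertices are joined by saddle connections in $\Delta_P$ and in $\Delta_Q$.

A *regular line* is a complete geodesic missing the vertices. It divides the space into two convex halves. Which half contains a given vertex is determined by a finite part of the sequence of sides that the line crosses. So, by hypothesis, any partition of finitely many vertices made by a regular line in $\Delta_P$ is also made by one in $\Delta_Q$.

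**Step 1: a saddle connection $[v,w]$ of $\Delta_P$ is one of $\Delta_Q$.**

Otherwise the geodesic from $v$ to $w$ in $\Delta_Q$ passes through a third vertex $u$. Then no regular line of $\Delta_Q$ separates $u$ from both $v$ and $w$.

In $\Delta_P$, let $q$ be the point of $[v,w]$ nearest to $u$. For all but countably many $m\in(q,u)$, the line through $m$ perpendicular to $[q,u]$ is regular. This line cannot meet $[v,w]$, since that would give a triangle with angles at least $\pi/2$ at both $q$ and $m$. So it separates $u$ from $v$ and $w$, a contradiction.

**An observation.** Sweep a saddle connection $[v,u]$ in a transverse direction. If the resulting open half-strip contains no vertex, then both its boundary rays contain further vertices. Indeed, the interior rays eventually have the same code, so they are periodic by (F6). The corresponding deck transformation translates $v$ and $u$ along the boundary rays.

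**Step 2: a saddle connection $[v,w]$ of $\Delta_Q$ is one of $\Delta_P$.**

Otherwise the geodesic from $v$ to $w$ in $\Delta_P$ begins with a saddle connection $[v,u]$, where $u\ne w$. It leaves $u$ at an angle at least $\pi$ from $[u,v]$, measured on one side of that segment.

On that side, sweep the closed segment $[v,u]$ in directions tending to that of $\overrightarrow{vu}$. By the observation, each sweep reaches a first vertex. This gives flat triangles $(v,u,z_n)$, containing no other vertices, whose angles at $v$ decrease strictly to zero. Their angles at $u$ are less than $\pi$, so $[u,z_n]$ separates $v$ from $w$.

By Step 1, the three sides of each triangle are saddle connections in $\Delta_Q$, where they again bound a flat triangle with no other vertices. Separation and the order of saddle connections at a vertex are combinatorial. They can be read from the cyclic order of the vertices on the boundary of a finite union of copies of the polygon.

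So in $\Delta_Q$ the segment $[v,w]$ crosses each $[u,z_n]$. The angles $\angle uvz_n$ therefore decrease to a limit $\theta$ with
$$0<\angle uvw\le\theta<\pi.$$
A bounded sector at $v$ contains only finitely many saddle connections of bounded length, so $|vz_n|\to\infty$.

The triangles thus converge to a half-strip based on $[v,u]$, in direction $\theta$, with no interior vertex. By the observation, its boundary ray from $v$ contains another vertex. For large $n$ this vertex lies in the triangle $(v,u,z_n)$, a contradiction. ∎

## 8. Proofs of Theorem A and Corollary C

Consider boxes whose discs and arcs have rational parameters. For a finite family $\mathbf B$ of these, let $\mathcal A(\mathbf B)$ be the open set of polygons whose interior contains all the closed discs. Let $\mathcal G(\mathbf B)\subset\mathcal A(\mathbf B)$ consist of those polygons with a null-homologous periodic trajectory meeting every box of $\mathbf B$.

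The set $\mathcal G(\mathbf B)$ is open by Lemma 4.1, and it is dense in $\mathcal A(\mathbf B)$ by Theorem 6.2. Hence
$$\bigcap_{\mathbf B}\Big(\mathcal G(\mathbf B)\cup\big(\mathcal P_k\setminus\overline{\mathcal A(\mathbf B)}\big)\Big)$$
is a dense $G_\delta$. Remove from it the closed nowhere dense set of polygons with all angles in $\frac\pi2\mathbb Z$, and call the result $\mathcal R_k$.

For $P\in\mathcal R_k$, enumerate the rational boxes whose closed discs lie in the interior of $P$. Choose a null-homologous periodic trajectory $\gamma_n$ meeting the first $n$ of them. These trajectories are stable and satisfy part 1 of Theorem A.

Each word of $P$ is realized on an open subset of the phase space, so it occurs in all but finitely many $\gamma_n$. If $[\gamma_n]\in D(Q)$ for infinitely many $n$, then every word of $P$ is a word of $Q$. Theorem B gives part 2.

In each case of Corollary C, periodic trajectories are dense in the phase space of $P$, by [BGKT], [T], or Theorem A. So every word of $P$ occurs in a periodic trajectory. The inclusion $D(P)\subset D(Q)$ makes it a word of $Q$, and Theorem B applies. ∎

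## References

[BGKT] M. Boshernitzan, G. Galperin, T. Krüger, S. Troubetzkoy, *Periodic billiard orbits are dense in rational polygons*, Trans. Amer. Math. Soc. 350 (1998).

[BT] J. Bobok, S. Troubetzkoy, *Homotopical rigidity of polygonal billiards*, arXiv:1205.5340.

[CE] J. Chaika, A. Eskin, *Every flat surface is Birkhoff and Oseledets generic in almost every direction*, J. Mod. Dyn. 9 (2015).

[DELS] M. Duchin, V. Erlandsson, C. Leininger, C. Sadanand, *You can hear the shape of a billiard table: symbolic dynamics and rigidity for flat surfaces*, Comment. Math. Helv. 96 (2021); arXiv:1804.05690.

[EMa] A. Eskin, H. Masur, *Asymptotic formulas on flat surfaces*, Ergodic Theory Dynam. Systems 21 (2001).

[EMM] A. Eskin, M. Mirzakhani, A. Mohammadi, *Isolation, equidistribution, and orbit closures for the $SL(2,\mathbb R)$ action on moduli space*, Ann. of Math. 182 (2015).

[Fi] S. Filip, *Semisimplicity and rigidity of the Kontsevich–Zorich cocycle*, Invent. Math. 205 (2016).

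[Fo1] G. Forni, *Deviation of ergodic averages for area-preserving flows on surfaces of higher genus*, Ann. of Math. 155 (2002).

[Fo2] G. Forni, *Existence of a periodic orbit for billiards in polygons*, arXiv:2606.10102.

[GKT] G. Galperin, T. Krüger, S. Troubetzkoy, *Local instability of orbits in polygonal and polyhedral billiards*, Comm. Math. Phys. 169 (1995).

[GSV] G. Galperin, A. Stepin, Ya. Vorobets, *Periodic billiard trajectories in polygons: generating mechanisms*, Russian Math. Surveys 47 (1992).

[H] W. P. Hooper, *Periodic billiard paths in right triangles are unstable*, Geom. Dedicata 125 (2007).

[KMS] S. Kerckhoff, H. Masur, J. Smillie, *Ergodicity of billiard flows and quadratic differentials*, Ann. of Math. 124 (1986).

[L] E. Lanneau, *Connected components of the strata of the moduli spaces of quadratic differentials*, Ann. Sci. Éc. Norm. Supér. 41 (2008).

[MW] M. Mirzakhani, A. Wright, *Full-rank affine invariant submanifolds*, Duke Math. J. 167 (2018); arXiv:1608.02147.

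[T] S. Troubetzkoy, *Periodic billiard orbits in right triangles II*, arXiv:math/0505637.

[W] A. Wright, *The field of definition of affine invariant submanifolds of the moduli space of abelian differentials*, Geom. Topol. 18 (2014); arXiv:1210.4806.
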